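\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\op}{\operatorname}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
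\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\so}{\op{SO}^\circ}
\newcommand{\Ad}{\op{Ad}}
\newcommand{\vol}{\op{vol}}
\newcommand{\dep}{\op{depth}}
\newcommand{\supp}{\op{supp}}

\begin{document}
\title[Rigidity via a single slice]{Rigidity of self-joinings and Anosov groups via a single slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be an Anosov subgroup of a semisimple real algebraic group $G$ with respect to a minimal parabolic subgroup $P$, with limit set $\La\subset G/P$ and affinity exponent $s_\Ga$. If every non-elementary subgroup of $\Ga$ is Zariski dense, we prove that
$$\dim_H(V\cap\La)\le\max\{0,\ s_\Ga-\op{codim}V\}$$
for \emph{every} real algebraic subvariety $V\subset G/P$. For arbitrary $\Ga$, a slice that is too large produces a non-elementary subgroup that is not Zariski dense. Applied to self-joinings, this gives rigidity criteria for convex cocompact Kleinian groups involving only one set of positive dimension. For instance, if the boundary map agrees with a $C^1$ immersion on such a set, then it is M\"obius on the limit set of a non-elementary subgroup. The proofs rest on an entropy inequality that holds for all ergodic measures on the space of geodesics of $\Ga$.
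\end{abstract}
\maketitle

\section{Introduction}
Let $n,m\ge1$. Consider a non-elementary convex cocompact subgroup $\Ga<\so(n+1,1)$ with limit set $\La\subset\S^n$, and a faithful convex cocompact representation $\rho:\Ga\to\so(m+1,1)$. Write $f:\La\to\S^m$ for the equivariant boundary map. Since the work of Mostow, one has asked how little regularity of $f$ suffices to make $\rho$ algebraic. Tukia \cite{Tu} gave a criterion in terms of the derivative at one conical point. Kim and Oh \cite{KO1,KO2} gave criteria in terms of circles. Suppose that $n,m\ge2$, that both groups are Zariski dense and that $\S^n-\La$ is disconnected. They show in \cite{KO2} that if the slices $C\cap\La$ by circles which $f$ sends into proper spheres fill a set of positive Hausdorff measure in the dimension of $\La$, then $f$ is M\"obius.

Those theorems concern $f$ on a whole neighborhood in $\La$, or on a large family of whole slices. We show that a thin piece of one slice already has algebraic consequences.

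\begin{theorem}\label{curve}
Let $n=m\ge2$. Suppose that a subset of $\La$ of positive Hausdorff dimension lies on a $C^1$ curve and is mapped by $f$ into a $C^1$ hypersurface. Then there is a non-elementary subgroup $\D<\Ga$ such that either
\begin{enumerate}
\item the limit set of $\D$ or of $\rho(\D)$ lies in a proper subsphere, or
\item $\rho|_\D$ is a conjugation by a M\"obius transformation.
\end{enumerate}
\end{theorem}

We write $\delta(\D)$ for the critical exponent of $\D$.

\begin{theorem}\label{smooth}
Let $n,m\ge1$, and let $\phi$ be a $C^1$ immersion of a $C^1$ submanifold of $\S^n$ (for example an arc or an open set) into $\S^m$. If
$$\dim_H\{\xi\in\La: f(\xi)=\phi(\xi)\}>s>0,$$
then there is a non-elementary subgroup $\D<\Ga$ with $\delta(\D)\ge s$ on whose limit set $f$ coincides with a M\"obius map between two subspheres.
\end{theorem}

The bound on $\delta(\D)$ is optimal, since the limit set of $\D$ has dimension at least $\delta(\D)$ \cite{BJ}. As an example, take two hyperbolic metrics on a closed surface which give different lengths to every closed curve. The boundary homeomorphism between them agrees with each $C^1$ diffeomorphism of the circle only on a set of dimension zero.

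\begin{remark}
One cannot take $\D=\Ga$ in general: a twist or a bending is a conjugation on the fundamental group of a subsurface. For this reason, and because \cite{KO2} makes no assumption on the dimension of the slices, these theorems do not formally contain the theorem of Kim and Oh.
\end{remark}

\subsection*{Slices of Anosov limit sets}
As in \cite{KO1,KO2}, we view the graph of $f$ as the limit set of the self-joining $\Ga_\rho=(\op{id}\times\rho)(\Ga)$, which is an Anosov subgroup of a higher rank group. The hypotheses above say that this limit set has an unexpectedly large intersection with a submanifold. Our main result treats such intersections in general.

Let $G$ be a connected semisimple real algebraic group with Furstenberg boundary $\F=G/P$ and Cartan projection $\mu:G\to\fa^+$. In this paper a finitely generated subgroup $\Ga<G$ is \emph{Anosov} if there are $c,C>0$ with $\alpha(\mu(\ga))\ge c|\ga|-C$ for all $\ga\in\Ga$ and all positive roots $\alpha$, where $|\cdot|$ is word length. Then $\Ga$ is hyperbolic, its limit set $\La\subset\F$ is a copy of $\partial\Ga$, and distinct points of $\La$ are transverse \cite{GW,KLP,BPS}. We assume that $\Ga$ is non-elementary.

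For $v\in\fa^+$, list the numbers $\alpha(v)$, $\alpha>0$, with multiplicity. Let $\Phi_s(v)$ be the sum of the $s$ smallest ones. We interpolate linearly between integers, and extend proportionally to $s$ beyond $\dim\F$. The \emph{affinity exponent} of a subgroup $\D<\Ga$ is
$$s_\D=\inf\Big\{s\ge 0:\sum_{\ga\in\D}e^{-\Phi_s(\mu(\ga))}<\infty\Big\}.$$
The number $s_\Ga$ is the expected value of $\dim_H\La$; see \cite{PSW,LL,LPX}. Let $Z_\D\subset\F$ be the Zariski closure of the limit set of $\D$. It equals $\F$ when $\D$ is Zariski dense.

\begin{theorem}\label{main}
Let $\Ga<G$ be Anosov and let $V\subset\F$ be a real algebraic subvariety.
\begin{enumerate}
\item If $\dim_H(V\cap\La)>0$, then some non-elementary subgroup $\D<\Ga$ satisfies
$$\dim V+s_\D>\dim Z_\D .$$
\item If every non-elementary subgroup of $\Ga$ is Zariski dense in $G$, then
$$\dim_H(V\cap\La)\le\max\{0,\ s_\Ga-\op{codim}V\}.$$
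\end{enumerate}
\end{theorem}

No arithmetic or Diophantine condition is imposed on $\Ga$ or $V$. Whenever $\dim_H\La=s_\Ga$, the Marstrand--Mattila slicing theorem shows that the bound in (2) cannot be lowered. The hypothesis of (2) holds for generic free subgroups \cite{BGGT}, and for generic Hitchin representations into $\op{SL}_d(\R)$, $d\ge3$ \cite{LRW}. Hitchin groups have $s_\Ga\le1$ by \cite{PS}, so we obtain:

\begin{cor}
The limit curve of a generic Hitchin representation meets every proper subvariety of the flag variety in a set of Hausdorff dimension zero.
\end{cor}

Bounds for \emph{every} slice of a dynamically defined set go back to the conjectures of Furstenberg \cite{Fu}, proved by Shmerkin \cite{Sh} and Wu \cite{Wu}. See \cite{Al} for self-affine carpets and \cite{SU} for non-homogeneous self-similar sets. For Anosov groups it was known that proper subvarieties are null for Patterson--Sullivan and Gibbs measures when $\Ga$ is Zariski dense \cite{KO3,DKLZ}. The projection theorems of \cite{BHR,LPX,LPZ} concern measures generated by independent random products. To reach every slice we have to allow arbitrary ergodic measures.

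\subsection*{On the proof of Theorem \ref{main}}
Magnifying a large slice, as in \cite{Fu}, gives a stationary random geodesic of $\Ga$, with entropy $h$ and Lyapunov vector $v$, together with a random subvariety through its forward endpoint. A positive amount $h_U$ of the entropy is carried along this subvariety. We show that the subvariety may be taken to be an orbit of a unipotent group $U$, and that the random geodesic is carried by a subgroup $\D$ for which $Z_\D$ is the closure of an orbit of a unipotent group $U^+\supset U$. The key inequality (Theorem \ref{entropy}) is
$$h\ \ge\ h_U+\big|\op{tr}(\op{ad}v\,|\,\fu^+/\fu)\big| .$$
That is, positive entropy along $U$ forces the largest possible entropy transverse to $U$.

To prove it we use two moves. One slides the forward endpoint along $U$. The other changes the geodesic in the remote past. Both preserve the measure and they almost commute. Their commutators push the forward endpoint slightly off its $U$-orbit, and after rescaling these displacements fill a nilpotent group. The use of commutators comes from the high entropy method of Einsiedler and Katok \cite{EK}, and the magnification of small displacements is akin to the drift argument of Benoist and Quint \cite{BQ}. Here there is no higher rank action and no independence, and martingale convergence replaces both. The splitting of entropy into leafwise and transverse parts follows Ledrappier and Young \cite{LY}.

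\subsection*{Organization}
Section \ref{s2} describes the Zariski closures of conditional measures and states the entropy inequality. Section \ref{s3} constructs the boxes in which the commutators move. Section \ref{s4} proves the inequality. The theorems above are deduced in Section \ref{s5}.

\section{Conditional measures and their Zariski closures}\label{s2}
Fix a Cartan decomposition $G=K\exp(\fa^+)K$, put $A=\exp\fa$, and let $M$ be the centralizer of $A$ in $K$. Let $\fn^+$ and $\fn^-$ be the sums of the negative and of the positive root spaces respectively, with groups $N^\pm$, and let $P=MAN^-$. Put $g^+=gP$ and $g^-=gw_0P$, where $w_0$ is the longest Weyl element. Then $N^\pm$ fixes $e^\mp$ and acts simply transitively on the Zariski open set of points transverse to $e^\mp$. Conjugation by $\exp v$ contracts $N^+$ when $v\in\op{int}\fa^+$.

We give $\fg$ a $K$-invariant inner product for which the root decomposition is orthogonal. A subspace of $\fg$, or the corresponding connected subgroup, is \emph{$v$-graded} if it is invariant under $\op{ad}v$. For $v$-graded subspaces $\fu\subset\fu'\subset\fn^+$ set
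$$J_v(\fu'/\fu)=-\op{tr}(\op{ad}v\,|\,\fu'/\fu)\ \ge\ \Phi_{\dim(\fu'/\fu)}(v).$$

\subsection*{Geodesic processes}
Let $\Ga<G$ be Anosov, with an ordered finite symmetric generating set. A word is \emph{normal} if it is the lexicographically least geodesic word for the element it represents. Subwords of normal words are normal. The \emph{shadow} $O(\ga)\subset\La$ is the set of endpoints of the normal rays that begin with the normal word of $\ga$.

Let $\Sigma$ be the space of bi-infinite sequences $x=(x_i)$ all of whose finite subwords are normal, with shift $T$. Put $\ga_n=x_1\cdots x_n$ and
$$\xi(x)=\lim \ga_n,\qquad \eta(x)=\lim(x_{-n}\cdots x_0)^{-1}.$$
We use the following standard consequences of hyperbolicity and the Morse lemma for Anosov groups \cite{KLP,BPS}.
\begin{enumerate}
\item[(A1)] Each point of $\La$ is the endpoint of at least one and of boundedly many normal rays. There are $\ell_0$ and a compact set of transverse pairs which contains $(\ga^{-1}\xi,\eta(x))$ whenever $x\in\Sigma$, $\ga=x_{1-\ell_0}\cdots x_0$ and $\xi\in O(\ga)$.
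\item[(A2)] If $k\in K$ and $k^+\in O(\ga)$, then $\ga=k\exp(\mu(\ga))q$ with $q$ in a fixed compact set. For some $r_0>0$, each $\ga$ maps the $r_0$-neighborhood of $\ga^{-1}O(\ga)$ to a set of diameter $O(e^{-c|\ga|})$.
\item[(A3)] $\mu(\ga\ga')=\mu(\ga)+\mu(\ga')+O(1)$ whenever $|\ga\ga'|=|\ga|+|\ga'|$.
\end{enumerate}

A \emph{frame} of $x$ is an element $g\in G$ with $g^+=\xi(x)$ and $g^-=\eta(x)$. Fix a Borel map $k:\F\to K$ with $k(\eta)^-=\eta$, and let $g_0(x)$ be the frame lying in $k(\eta(x))N^+$. These frames are bounded by (A1). By (A2),
\begin{equation}\label{cocycle}
\ga_n\,g_0(T^nx)=g_0(x)\,a_n(x),\qquad a_n(x)\in\exp(\mu(\ga_n)+O(1))M .
\end{equation}
Here $a_n(x)$ is the $AM$-part of $k(\eta)^{-1}\ga_nk(\ga_n^{-1}\eta)$, so it depends only on the letters $x_i$ with $i\le n$.

A \emph{process} is an invertible ergodic system $(\Omega,\P,T)$ on a standard probability space, with an equivariant map $\om\mapsto x\in\Sigma$. Its \emph{past} is $\cP=\sigma(x_i:i\le0)$ and its \emph{future} is $\sigma(x_i:i>0)$. Set
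$$h=H(x_1\mid\cP),\qquad v=\lim\tfrac1n\mu(\ga_n)\in\op{int}\fa^+ .$$
A $\sigma$-algebra $\A\supset\cP$ is \emph{admissible} if $T^{-1}\A=\A\vee\sigma(x_1)$. We write $h(\A)=H(x_1\mid\A)\le h$. By the ergodic theorem,
\begin{equation}\label{smb}
-\tfrac1n\log\P(x_1\cdots x_n\mid\A)\to h(\A)\quad\text{a.s.}
\end{equation}
Let $\nu^\A_\om$ be the law of $\xi$ given $\A$, and let $Z_\A(\om)$ be the Zariski closure of its support.

Everything below applies also to the reversed process $(x_{1-i}^{-1})$. Indeed, all we use about normal words is that they are unique geodesic representatives and are closed under taking subwords.

\begin{lemma}\label{hull}
Let $\A$ be admissible with $h(\A)>0$. Almost surely:
\begin{enumerate}
\item $Z_\A(\om)$ is irreducible, $\nu^\A_\om$ vanishes on its proper subvarieties, and $Z_\A(T\om)=x_1^{-1}Z_\A(\om)$;
\item for each frame $g$ there is a non-trivial connected $v$-graded subgroup $U<N^+$ such that $Z_\A(\om)\cap gN^+e^+=gUe^+$;
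\item some point of $Ue^+$ is transverse to $e^+$, and $\eta\in Z_\A(\om)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a subvariety \emph{minimal} for a measure if it has positive mass and its proper subvarieties are null. Minimal subvarieties are irreducible and meet in null sets, so there are countably many. By Noetherianity they cover almost every point. Let $Z(\om)$ be the one for $\nu^\A_\om$ that contains $\xi(\om)$. Since $x_1\nu^\A_{T\om}\ll\nu^\A_\om$, we have $Z(T\om)=x_1^{-1}Z(\om)$. Hence $\nu^\A_{T^n\om}(Z(T^n\om))$ is the mass of $Z(\om)$ for the law of $\xi$ given $\A$ and $x_1,\dots,x_n$. It tends to $1$ by martingale convergence. Its distribution does not depend on $n$, so it equals $1$. This proves (1).

Let $S(\om)=\{p\in N^+:g_0(x)pe^+\in Z(\om)\}$. Then $S(\om)=a_nS(T^n\om)a_n^{-1}$. Fix a degree, and take the Pl\"ucker vector of the space of polynomials of at most that degree vanishing on $\log S(\om)$. If it had non-zero components in two eigenspaces of $v$, the ratio of their norms would tend to $0$ or $\infty$ along the orbit, by \eqref{cocycle}. This contradicts Poincar\'e recurrence. So $S=S(\om)$ is invariant under $\delta_t(p)=e^{tv}pe^{-tv}$.

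The same holds at almost every other point of the atom of $\A$. Thus $p^{-1}S$ is $\delta_t$-invariant for a Zariski dense set of $p\in S$. For such $p$ we get $p\,\delta_t(p)^{-1}S=S$, and letting $t\to\infty$ gives $pS=S$. The left stabilizer of $S$ is algebraic, so it contains $S$. As $e\in S$, it equals $S$. This gives the group in (2) for the frame $g_0$, and the other frames differ by $AM$.

By \eqref{smb} and (A1), $\nu_\om^\A$ has no atoms. So $gUe^+$ contains a limit point $gue^+\ne\xi$, and $ue^+$ is transverse to $e^+$. Finally $g\,\delta_{-t}(u)e^+=ge^{-tv}ue^+\to ge^-=\eta$.
\end{proof}

\subsection*{The subgroup carrying a process}
Suppose $h>0$. Put $Z^+=Z_\cP$, and let $Z^-$ be the Zariski closure of the support of the law of $\eta$ given the future. The next theorem may be compared with the symmetry of entropy for higher rank actions in \cite{EL}.

\begin{theorem}\label{carrier}
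If $h>0$, then $Z^+=Z^-$ almost surely, and this variety $Z$ takes only countably many values.
\end{theorem}
\begin{proof}
Embed $\F$ in $\mathbb P(W)$, where $W$ is a proximal irreducible representation in which $P$ is the stabilizer of the highest weight line. For $k\ge1$ let $E^\pm\subset\op{Sym}^kW$ be the span of $Z^\pm$ under the Veronese map. Every subvariety is determined by its span for large $k$. So it suffices to fix $k$ and prove the theorem for $E^\pm$. By ergodicity, the dimension of $E^+$ is constant, and its law is either purely atomic or non-atomic.

\emph{Step 1: expansion.} Assume that the law of $E^+$ is non-atomic. Let $x,x'$ be two copies of the process which share the letters $x_1,\dots,x_N$ and are conditionally independent given them. Put $E_j=E^+(T^jx)$ and $E_j'=E^+(T^jx')$. Let $\varphi_j$ be the orthogonal projection of $E_j$ to $(E_j')^\perp$, and put $d_j=\|\varphi_j\|$. Then $0<d_j\le1$ and $|\log(d_{j+1}/d_j)|\le C$. Since $E^+$ is a function of the past, $d_j\to0$ in probability as $j\to\infty$, uniformly in $N\ge j$.

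We claim that there is $c>0$ with the following property. For each $\e>0$ and each large $m$, all but $o(N)$ indices $j\le N$ satisfy
\begin{equation}\label{expand}
\P(d_{j+m}\ge e^{cm}d_j)\ge1-\e .
\end{equation}
Let $\mathcal G_j=\sigma(x_i,x'_i:i\le j)$. Conditional independence gives
$$I(x_1\cdots x_N;\mathcal G_0)\le2I(x_1\cdots x_N;\cP)=o(N).$$
Hence the non-negative numbers $h-H(x_{j+1}\mid\mathcal G_j)$, $0\le j<N$, have sum $o(N)$. By Pinsker's inequality, for all but $o(N)$ indices, the law of $x_{j+1}\cdots x_{j+m}$ given $\mathcal G_j$ is on average $o(1)$-close in total variation to its law given $(x_i)_{i\le j}$. To prove \eqref{expand} we may therefore sample this block $\ga$ from the latter law. Continue it to a point $\zeta\in\mathbb P(E_j)$ with law $\nu^\cP_{T^jx}$.

By Lemma \ref{hull}(1) this law vanishes on proper subspaces of $E_j$. By compactness of the set of linear maps of norm one, there is $\kappa=\kappa(\e)>0$ such that $\|\varphi_j(\zeta)\|\ge\kappa d_j\|\zeta\|$ with probability at least $1-\e/2$. By \eqref{cocycle}, $\ga$ contracts a ball of fixed radius about $\ga^{-1}\zeta$ in $\mathbb P(\op{Sym}^kW)$ by a factor $O(e^{-2cm})$, for some $c>0$. So on this event
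$$d_{j+m}\ \ge\ \op{dist}(\ga^{-1}\zeta,\ga^{-1}\mathbb P(E_j'))\ \ge\ C^{-1}\min\{1,\kappa e^{2cm}d_j\}.$$
As $d_j$ is small in probability, \eqref{expand} follows.

\emph{Step 2: $E^+$ is a function of the future.} In the non-atomic case, sum $\log(d_{j+m}/d_j)$ over $j$. By \eqref{expand}, for small $\e$ we get $d_0\le e^{-cN/2}$ with probability at least $1-\sqrt\e-o(1)$. So $d_0\to0$ in probability as $N\to\infty$, which is the assertion. In the atomic case, the conditional probability of the value $E^+(x)$ given $(x_i)_{i>-n}$ tends to $1$. Its distribution does not depend on $n$, so it equals $1$.

\emph{Step 3.} Since $\eta\in\mathbb P(E^+)$, Step 2 gives $E^-\subset E^+$. Reversing time gives equality. If the common law were non-atomic, Step 1 would apply in both time directions to the same pair $x,x'$. For some $j$ and $m$, both $d_{j+m}\ge e^{cm}d_j$ and $d_j\ge e^{cm}d_{j+m}$ would then hold with positive probability. This contradicts $d_j>0$.
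\end{proof}

\begin{lemma}\label{growth}
Let $Z_*$ be a value of $Z$ of positive probability, and let $\D$ be its stabilizer in $\Ga$. Then $\D$ is non-elementary and $Z_\D=Z_*$. If $\psi$ is a continuous function on $\fa^+$, homogeneous of degree one, and $\sum_{\ga\in\D}e^{-\psi(\mu(\ga))}<\infty$, then $h\le\psi(v)$.
\end{lemma}
\begin{proof}
If $Z(x)=Z(T^nx)=Z_*$, then $\ga_n\in\D$. By recurrence, $\xi$ lies in the limit set of $\D$ almost surely on $\{Z=Z_*\}$. So this limit set is uncountable and $Z_*\subset Z_\D$. Conversely $Z_*\cap\La$ is an infinite closed $\D$-invariant set, so it contains the limit set of $\D$.

The probability that $Z(x)=Z(T^nx)=Z_*$ is bounded below for infinitely many $n$. For those $n$, the Shannon--McMillan--Breiman theorem gives $e^{nh-o(n)}$ elements of $\D$ with Cartan projection $nv+o(n)$. The last assertion follows.
\end{proof}

\subsection*{Adapted frames}
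Let $\A$ be admissible with $h(\A)>0$. Then $Z_\A\subset Z$. For each frame $g$, Lemma \ref{hull} provides $v$-graded groups $U<U^+<N^+$ and $U^-<N^-$ such that
$$Z_\A=\overline{gUe^+},\qquad Z=\overline{gU^+e^+}=\overline{gU^-e^-}\qquad\text{(Zariski closures)}.$$
Let $\theta(\om)$ be the triple of their Lie algebras in the frame $g_0$. Then $\theta(T^n\om)=a_n^{-1}\theta(\om)$. Orbits of $AM$ in a product of Grassmannians are locally closed, so by ergodicity $\theta$ takes its values in a single orbit. Fix a triple $(\fu,\fu^+,\fu^-)$ in this orbit, with stabilizer $L<AM$. A frame is \emph{adapted} to $\om$ if it produces this triple. The adapted frames form a coset $g(\om)L$, and we choose $g(\om)$ measurably. Define
\begin{gather*}
\cP^+=\cP\vee\sigma(gLN^+),\qquad \cS=\cP\vee\sigma(gLU),\\
\cP^-=\sigma(x_i:i>0)\vee\sigma(gLN^-).
\end{gather*}
The $\sigma$-algebras $\cP^+\subset\cS$ are admissible, and $\cP^+=\cP\vee\sigma(\theta)$. The first part of the next lemma is a case of the invariance principle of \cite{Le,AV}.

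\begin{lemma}\label{invariance}
We have $h(\cP^+)=h$, and the law of $\eta$ given $\cP^-$ is its law given the future. Moreover $h(\cS)\ge h(\A)$, and the law of $\xi$ given $\cS$ is carried by $gUe^+$ and vanishes on its proper subvarieties.
\end{lemma}
\begin{proof}
The group $\exp(\R v)$ acts trivially on the compact manifold of triples of $v$-graded subspaces. So $a_j^{-1}$ acts on it with Lipschitz constant $e^{o(j)}$. Let $\theta_n$ be a discretization of $\theta$ at scale $e^{-\e n}$. Then
$$nh\le H(\theta_n)+\sum_{0\le j<n}H\big(x_{j+1}\mid (x_i)_{i\le j},\theta_n\big),\qquad H(\theta_n)=O(\e n).$$
The data in the $j$-th term determine $\theta(T^j\om)$ up to an error which tends to $0$ in probability, uniformly in $j<n$. Approximating $\theta$ by a finite partition with null boundary, we see that each term is at most $h(\cP^+)+o(1)$. Hence $h(\cP^+)=h$. Equivalently, $\theta$ and the future are independent given $\cP$. The statement on $\cP^-$ follows by reversing time.

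The last two entries of $\theta$ are functions of $x$, so by this independence they are $\cP$-measurable. Write $g_0=k(\eta)p$ with $p\in N^+$. The first entry of $\theta$, and the coset of $p$ modulo the corresponding group, are determined by $\eta$ and $Z_\A$. Thus $\cS\subset\A$. So $h(\cS)\ge h(\A)$, and the law of $\xi$ given $\cS$ is an average of measures $\nu^\A$ that have the same variety $Z_\A$.
\end{proof}

\begin{theorem}[Entropy inequality]\label{entropy}
For every process and every admissible $\A$ with $h(\A)>0$,
$$h\ \ge\ h(\A)+J_v(\fu^+/\fu).$$
\end{theorem}

The proof occupies the next two sections, in which $U$, $U^\pm$ and $L$ are fixed.

\section{Boxes and loops}\label{s3}
If $am\in AM$ preserves a subspace of $\fg$, so does the one-parameter subgroup of $A$ through $a$. Hence $L=\exp(\fa_0)(L\cap M)$ for a subspace $\fa_0\subset\fa$ containing $v$. For $z\in\fa_0$ put
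$$\dep(z)=\min_{\alpha>0}\alpha(z),\qquad y^z=e^{-z}ye^{z}.$$
We say that $z$ is \emph{deep} if its depth is large. As the depth tends to infinity, $y^z\to e$ for $y\in N^-$ and $u^{-z}\to e$ for $u\in N^+$.

\subsection*{Boxes}
Let $\lambda_1,\dots,\lambda_p$ be the weights of $\fa_0$ on $\fu^-$. For a non-zero $\bn\in\mathbb Z_{\ge0}^p$, let $\fh_\bn$ be the span of the iterated brackets of vectors $\Ad(u)Y$, with $u\in U$ and $Y$ a weight vector in $\fu^-$, in which the weight $\lambda_i$ occurs exactly $n_i$ times. Each $\fh_\bn$ is invariant under $LU$, and in particular $v$-graded. The sum $\fh=\sum\fh_\bn$ is the Lie algebra generated by $\Ad(U)\fu^-$.

\begin{lemma}
We have $\fh\cap\fn^+=\fu^+$.
\end{lemma}
\begin{proof}
Both $U^+$ and $U^-$ preserve $g^{-1}Z$, hence so does $\exp\fh$. This gives $\fh\cap\fn^+\subset\fu^+$. Choose $u\in U$ with $ue^+$ transverse to $e^+$. The stabilizer of $ue^+$ in $N^-$ is trivial, so $\Ad(u^{-1})\fu^-$ meets $\op{Lie}P$ trivially. As $\fh$ is $v$-graded, we get $\dim(\fh\cap\fn^+)\ge\dim\fu^-=\dim Z=\dim\fu^+$.
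\end{proof}

The submodule of $\fg[t_1,\dots,t_p]$ generated by the spaces $t^\bn\fh_\bn$ is finitely generated. So there is $R$ such that every $\fh_\bn$ lies in the sum of the $\fh_{\bn'}$ with $\bn'\le\bn$ and $|\bn'|\le R$. Define
$$B(z)=\op{conv}\bigcup_{1\le|\bn|\le R}e^{-\sum n_i\lambda_i(z)}\{X\in\fh_\bn:\|X\|\le1\},\qquad B^+(z)=B(z)\cap\fu^+ .$$
These are symmetric convex bodies in $\fh$ and $\fu^+$, in the spirit of the balls of Nagel, Stein and Wainger \cite{NSW}. Let $\vol(z)$ be the measure of $\exp(B^+(z))U/U$ for a fixed invariant measure on $U^+/U$. Directly from the definition,
\begin{equation}\label{mono}
B(z)\subset e^{C\|z-z'\|}B(z'),\qquad B(z)\subset e^{-t}B(z')\ \text{ if }\dep(z-z')\ge t\ge0 .
\end{equation}
Taking $z'=0$, and also exchanging the roles of $z$ and $z'$, places $B(z)$ between balls of radii comparable to $e^{-C\|z\|}$ and $e^{-\dep(z)}$.

\begin{lemma}\label{box}
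Let $Q\subset LU$ be compact and $t_0>0$. There is $C$ such that for all sufficiently deep $z$ and all $0<t\le t_0$:
\begin{enumerate}
\item $\Ad(Q)B(z)\subset CB(z)$, and $\exp(tB(z))^2\subset\exp(CtB(z))$;
\item if $q$ is a product of at most ten elements of $Q\cup\exp(tB(z))$, then $qe^+\in\exp(CtB^+(z))Ue^+$.
\end{enumerate}
Moreover, for each $t>0$ the measure of $\exp(tB^+(z))U/U$ is comparable to $\vol(z)$, uniformly in sufficiently deep $z$. For deep $z,z'$ we have $|\log\vol(z)-\log\vol(z')|=O(1+\|z-z'\|)$.
\end{lemma}
\begin{proof}
The first inclusion holds since each $\fh_\bn$ is $LU$-invariant. By the choice of $R$ and multilinearity,
\begin{equation}\label{nil}
\text{a bracket of $r$ elements of $B(z)$ lies in }C^re^{-\max\{r-R,0\}\dep(z)}B(z).
\end{equation}
So, in the norm with unit ball $B(z)$, the Campbell--Hausdorff series converges on any given ball, uniformly in sufficiently deep $z$. This proves (1).

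The projections of $\fh$ to $\fu^+$ and to $\fh\cap\op{Lie}P$ preserve $B(z)$. The inverse function theorem therefore gives $\exp(tB(z))\subset\exp(CtB^+(z))P$ for small $t$, uniformly in $z$. For $t\le t_0$, apply this to $z-rv$ with $r$ a large constant, and use \eqref{mono}. For (2), use (1) to write $q=q_1\exp X$ with $q_1\in LU$ bounded and $X\in CtB(z)$. Factor $\exp X$ as above, and move $q_1$ to the right by (1). Then use $q_1e^+\in Ue^+$.

Haar measure on $U^+$ is Lebesgue measure in exponential coordinates. By (1) and a packing argument, $\exp(tB^+(z))$ is covered by $O_{t,t'}(1)$ left translates of $\exp(t'B^+(z))$, for any $t,t'>0$. This gives the comparison of measures. Applying it with \eqref{mono} along the segment from $z$ to $z'$ gives the last estimate.
\end{proof}

\subsection*{Loops}
For $u'_1,\dots,u'_\ell\in U$ and $y'_1,\dots,y'_\ell\in U^-$, set $y_0'=e$ and
$$\op{hol}_z(u',y')=\prod_{r=1}^\ell u'_r\,\big((y'_{r-1})^{-1}y'_r\big)^z\,(u'_r)^{-1}.$$
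Consider pairs $\bp$ of sequences $(u_i)_{i\ge0}$ in $U$ and $(y_k)_{k\ge0}$ in $U^-$ with $u_0=y_0=e$, with the product topology. Such a pair is \emph{rich} if the closure of each of the two sequences carries a probability measure that vanishes on all proper subvarieties of its group. A \emph{loop} is a finite list of index pairs $(i_r,k_r)_{1\le r\le\ell}$ with $k_\ell=0$.

\begin{prop}\label{loop}
Let $\bp$ be rich and $t>0$. There are $\e>0$ and a finite set of loops with the following property. For every sufficiently deep $z$ and every $b\in\exp(tB^+(z))$, one of these loops satisfies
$$\op{hol}_z(u',y')\in b\exp B(z)$$
whenever $u'_r$ and $y'_r$ are within $\e$ of $u_{i_r}$ and $y_{k_r}$ for all $r$.
\end{prop}
\begin{proof}
Suppose not, and enumerate all loops. There are $z_n$ with depth tending to infinity and $b_n\in\exp(tB^+(z_n))$ for which the first $n$ loops fail with $\e=1/n$. By John's theorem we can identify $\fh$ linearly with a fixed Euclidean space, in a way depending on $n$, so that the bodies $B(z_n)$ are uniformly comparable to the unit ball. Pass to a subsequence along which the following objects converge.
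\begin{itemize}
\item The bodies converge to a body $B_\infty$. By \eqref{nil}, the brackets converge to the bracket of a nilpotent Lie algebra $\fh_\infty$. The group laws converge locally uniformly to that of its simply connected group $H$, and $b_n\to b\in H$.
\item The homomorphisms $Y\mapsto\Ad(ue^{-z_n})Y$ on $\fu^-$ are locally bounded and polynomial in $u$ of bounded degree. They converge to homomorphisms $\iota_u:\fu^-\to\fh_\infty$. Their images generate $\fh_\infty$, because $B(z_n)$ is comparable to the symmetric convex hull of finitely many fixed bracket expressions in these maps.
\item We have $\Ad(e^{z_n})\Ad(ue^{-z_n})Y=\Ad(u^{-z_n})Y\to Y$. By the same description of $B(z_n)$, the maps $\Ad(e^{z_n})$ converge to a homomorphism $\pi:\fh_\infty\to\fu^-$ with $\pi\iota_u=\op{id}$.
\end{itemize}
We use the same letters for the group homomorphisms. Since $b_n\in N^+$, we have $\pi(b)\in N^+\cap U^-=\{e\}$.

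Consider the polynomial maps
$$\Psi_\ell(u'_1,\dots,u'_\ell,y'_1,\dots,y'_{\ell-1})=\prod_{r=1}^\ell\iota_{u'_r}\big((y'_{r-1})^{-1}y'_r\big),\qquad y'_0=y'_\ell=e .$$
The groups $\iota_u(U^-)$ generate $H$, so the images of the $\Psi_\ell$ cover $\ker\pi$. The values of the $\Psi_\ell$ at terms of $\bp$ form a subgroup of $H$, since loops can be concatenated and reversed. Let $H_1$ be its closure. It has countably many components, and each is an algebraic subvariety of $H$.

By richness and Fubini's theorem, $\Psi_\ell^{-1}(H_1)$ carries a probability measure vanishing on proper subvarieties. The preimage of some component has positive measure, and so it is the whole domain of $\Psi_\ell$. Thus $H_1\supset\ker\pi\ni b$. In particular some loop has its value in $b\exp(\frac12B_\infty)$. By locally uniform convergence this loop does not fail for large $n$, a contradiction.
\end{proof}

\section{Transverse entropy}\label{s4}
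We now prove Theorem \ref{entropy}. By Lemma \ref{invariance}, it suffices to show
\begin{equation}\label{goal}
h(\cP^+)-h(\cS)\ge J_v(\fu^+/\fu).
\end{equation}
We replace $\Omega$ by its factor consisting of the pairs $(x,gL)$. Then $T^{-j}\cS$ and $T^j\cP^-$ both increase to the whole $\sigma$-algebra as $j\to\infty$. For random quantities, $o(1)$ and $\approx$ refer to convergence in probability as $j\to\infty$, and \emph{tight} means bounded in probability uniformly in $j$.

\subsection*{Two moves}
The conditional measures on the atoms of $\cS$ and of $\cP^-$ are non-atomic, by \eqref{smb}. By Rokhlin's theorem we can identify the atoms measurably with circles and rotate each by an irrational angle. This gives measure preserving automorphisms $\sigma$ and $\tau$ of $\Omega$ whose invariant $\sigma$-algebras are $\cS$ and $\cP^-$. Put $\tau_j=T^j\tau T^{-j}$. The maps $\tau_j$ and $T^{-j}\sigma T^j$ fix every set of $T^j\cP^-$ and of $T^{-j}\cS$ respectively. Hence, for every measurable $F$ with values in a separable metric space,
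\begin{equation}\label{homoclinic}
F(\tau_j\om)\approx F(\om),\qquad F(T^{-j}\sigma\om)\approx F(T^{-j}\om).
\end{equation}

Let $w_j=x_{1-j}\cdots x_0$, and let $z_j$ be the orthogonal projection of $\mu(w_j)$ to $\fa_0$. Then $z_j/j\to v$ and $z_{j+1}-z_j$ is bounded. Both $\sigma$ and $\tau_j$ preserve the word $w_j$. By Theorem \ref{carrier} both preserve $Z$. The element
$$\tilde g_j(\om)=w_j\,g(\om)\,e^{-z_j}$$
is a frame adapted to $T^{-j}\om$. So it equals $g(T^{-j}\om)l_j(\om)$ with $l_j\in L$, and $l_j$ is tight by \eqref{cocycle}. Define $u_i\in U$ and $y_k\in U^-$ by
$$(g(\om)u_i)^+=\xi(\sigma^i\om),\qquad(\tilde g_j(\om)y_k)^-=\eta(\tau^kT^{-j}\om).$$
The frames $g(\om)u_i$ and $\tilde g_j(\om)y_k$ are adapted to $\sigma^i\om$ and $\tau^kT^{-j}\om$.

Call this pair of sequences $\bp_j(\om)$. It is rich, by the ergodic theorem for $\sigma$ and $\tau$ and Lemmas \ref{hull} and \ref{invariance}. Its first sequence is a fixed function of $\om$. Its second is a fixed function of $T^{-j}\om$, conjugated by $l_j$. So for each $\e>0$ there is a compact set of rich pairs which contains $\bp_j$ with probability at least $1-\e$, for every $j$.

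To a loop we attach the measure preserving map
$$W=\sigma^{-i_\ell}\,\tau_j^{k_\ell-k_{\ell-1}}\sigma^{i_\ell-i_{\ell-1}}\cdots\tau_j^{k_1}\sigma^{i_1}.$$

\begin{lemma}\label{move}
For a fixed loop, $\bp_j(W\om)\approx\bp_j(\om)$ and
$$g(W\om)=g(\om)\op{hol}_{z_j}(u',y')\,q,$$
where $u'_r\approx u_{i_r}$, $y'_r\approx y_{k_r}$, and $q\in UL$ satisfies $q\approx e$.
\end{lemma}
\begin{proof}
Write $g=g(\om)$, $\tilde g=\tilde g_j(\om)$ and $z=z_j$. Let $\om_r$ be the image of $\om$ under the first $2r$ factors of $W$. It has law $\P$. By \eqref{homoclinic} and induction on $r$, for every $F$,
$$F(\om_r)\approx F(\sigma^{i_r}\om),\qquad F(T^{-j}\om_r)\approx F(\tau^{k_r}T^{-j}\om).$$
In the same way $F(W\om)\approx F(\om)$ and $F(T^{-j}W\om)\approx F(T^{-j}\om)$.

Following the moves one at a time gives frames $g_r=gs_1t_1^z\cdots s_rt_r^z$ adapted to $\om_r$, with $s_r\in U$ and $t_r\in U^-$. Put $u'_r=s_1\cdots s_r$ and $y_r'=t_1\cdots t_r$. Note that
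$$w_jg_re^{-z}=\tilde g\,s_1^{-z}t_1\cdots s_r^{-z}t_r .$$
Suppose that the claimed approximations hold before step $r$, so that the earlier factors are tight. Then $g_{r-1}s_r$ differs from $gu'_r$ by left multiplication by an element $\approx e$. Its forward endpoint is $\xi(\om_r)\approx\xi(\sigma^{i_r}\om)$. Hence $u_r'\approx u_{i_r}$. Likewise $w_jg_re^{-z}$ differs from $\tilde gy_r'$ by such an element, and its backward endpoint is $\eta(T^{-j}\om_r)\approx\eta(\tau^{k_r}T^{-j}\om)$. Hence $y'_r\approx y_{k_r}$.

After the last factor of $W$ we obtain a frame $g'=g\op{hol}_z(u',y')u$ adapted to $W\om$, with $u\in U$ and $u\approx e$. Since $g'\approx g\approx g(W\om)$, we have $g(W\om)=g'l$ with $l\in L$ and $l\approx e$. This proves the formula. Finally $\tilde g_j(W\om)=w_jg'e^{-z}l\approx\tilde gy'_\ell\approx\tilde g$. So $l_j(W\om)\approx l_j(\om)$, and therefore $\bp_j(W\om)\approx\bp_j(\om)$.
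\end{proof}

\subsection*{The mass of tubes}
Let $\bar\nu=\bar\nu_\om$ be the law of $\xi$ given $Z$ and the letters $x_{1-\ell_0},\dots,x_0$. It takes countably many values, and it is preserved by $\sigma$ and by $\tau_j$ for $j\ge\ell_0$. By (A1):
\begin{equation}\label{bounded}
\begin{gathered}
\text{if $g(\om)$ lies in a given compact set, then}\\
\text{$\supp\bar\nu\subset g(\om)Qe^+$ for a fixed compact set $Q\subset U^+$.}
\end{gathered}
\end{equation}
Define the tube
$$\Theta_j(\om)=g(\om)\exp(B^+(z_j))\,Ue^+ .$$

\begin{prop}\label{gain}
For every $\e>0$ there is $D$ such that, for all large $m$ and all $j\ge j(m)$, with probability at least $1-\e$,
\begin{equation}\label{step}
\bar\nu(\Theta_j)\le D\,\frac{\vol(z_j)}{\vol(z_{j-m})}\,\bar\nu(\Theta_{j-m}).
\end{equation}
\end{prop}
\begin{proof}
Write $z=z_j$ and $z'=z_{j-m}$. Choose a compact set $\C\subset G$ and a compact set $\mathcal K$ of rich pairs which contain $g(\om)$ and $\bp_j(\om)$ with probability at least $1-\e/4$ each. Let $\mathcal E$ be the event that $\dep(z-z')\ge\sqrt m$ and that $z'$ is deep enough, in terms of $m$, for the uses of Section \ref{s3} below. It depends only on $w_j$. By (A3), it has probability at least $1-\e/4$ when $m$ and then $j$ are large. Call $\om$ \emph{bad} if $\om\in\mathcal E$, $g(\om)\in\C$ and \eqref{step} fails. We must show that $\P(\text{bad},\ \bp_j\in\mathcal K)\le\e/4$.

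Let $C_1$ be a large constant and $\kappa$ a small one, both depending only on $\C$, and assume $e^{-\sqrt m}\le\kappa$. On $\mathcal E$ choose, as a function of $w_j$, a maximal family $b_1,\dots,b_N\in\exp(\kappa B^+(z'))$ for which the sets $b_i\exp(C_1B^+(z))U$ are disjoint. By maximality, every $b\in\exp(\kappa B^+(z'))$ has the form $b_ipup'$ with $p,p'\in\exp(C_1B^+(z))$ and $u\in U$. Here $u$ is close to $e$, since all the other elements are. Lemma \ref{box} now gives
$$N\ge c\,\vol(z')/\vol(z)$$
with $c>0$ independent of $m$. By \eqref{mono}, the $b_i$ lie in $\exp(tB^+(z))$ for some $t=t(m)$, and $N$ is bounded in terms of $m$.

Apply Proposition \ref{loop} with this $t$ at each point of $\mathcal K$. It gives a finite set of loops that serves, with half the tolerance, for all pairs in a neighborhood of that point. Choose finitely many continuous functions $\beta_s\ge0$, each supported in one such neighborhood, with $\sum\beta_s\le1$ and with equality on $\mathcal K$. For each $s$ and $i$ choose, as a function of $w_j$, a loop for the target $b_i$, and let $W_{s,i}$ be the resulting map. The maps attached to loops preserve $w_j$, so $W_{s,i}$ preserves the measure on each level set of $w_j$ where it is defined. Only finitely many loops occur, independently of $j$. Thus Lemma \ref{move} gives
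\begin{equation}\label{average}
\begin{aligned}
\P(\text{bad},\ \bp_j\in\mathcal K)&\le\sum_s\E\Big[\frac{1_{\mathcal E}}N\sum_{i=1}^N\big(\beta_s(\bp_j)1_{\rm bad}\big)\circ W_{s,i}\Big]\\
&=\sum_s\E\Big[1_{\mathcal E}\,\beta_s(\bp_j)\,\frac{\#\{i:W_{s,i}\om\text{ is bad}\}}N\Big]+o(1).
\end{aligned}
\end{equation}

Fix $s$ with $\beta_s(\bp_j(\om))>0$ and put $\om_i=W_{s,i}\om$. Off an event of probability $o(1)$, we have for all $i$
$$g(\om_i)\in g(\om)\,b_i\exp(B(z))\,q_i$$
with $q_i$ in a fixed compact subset of $UL$. All the $\om_i$ have the same measure $\bar\nu$. For bad $\om_i$ put $X_i=\Theta_j(\om_i)\cap\supp\bar\nu$. By \eqref{bounded}, only a bounded part of $U$ is needed to write the points of $X_i$. So Lemma \ref{box}(2) gives, for $C_1$ large,
$$X_i\subset g(\om)\,b_i\exp(C_1B^+(z))Ue^+ .$$
Hence the $X_i$ are disjoint. Since $B(z)\subset\kappa B(z')$, the same lemma gives, for $\kappa$ small,
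$$X_i\subset\Theta_{j-m}(\om_{i'})\quad\text{whenever $\om_i$ and $\om_{i'}$ are bad.}$$
Choose the bad index $i'$ for which $\bar\nu(X_{i'})$ is least. Since \eqref{step} fails at $\om_{i'}$, the number of bad indices is at most
$$\frac{\bar\nu(\Theta_{j-m}(\om_{i'}))}{\bar\nu(\Theta_j(\om_{i'}))}\le\frac{\vol(z')}{D\vol(z)}\le\frac N{cD}.$$
So \eqref{average} is at most $(cD)^{-1}+o(1)$, and we take $D=8/(c\e)$.
\end{proof}

\begin{cor}\label{full}
For every $\e>0$, the probability that $\bar\nu(\Theta_k)\le e^{\e k}\vol(z_k)$ tends to $1$ as $k\to\infty$.
\end{cor}
\begin{proof}
Take $D$ from Proposition \ref{gain}. Choose $m$ so large that $\log D\le\e m$ and that, for each $j$, with probability at least $1-\e$ we have $\dep(z_{j'}-z_j)\ge0$ for all $j'\ge j+m$. This is possible by (A3) and the ergodic theorem. Call a multiple $j$ of $m$ in $[\e k,k-m]$ \emph{good} if this event and \eqref{step} both hold. For large $k$, with probability at least $1-2\sqrt\e$, all but a proportion $\sqrt\e$ of these multiples are good.

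For good $j$ we have $\Theta_{j'}\subset\Theta_j$ for all $j'\ge j+m$, by \eqref{mono}. Therefore
$$\bar\nu(\Theta_k)\le\prod_{j\text{ good}}D\,\frac{\vol(z_j)}{\vol(z_{j-m})}\le e^{O(\sqrt\e\,k)}\vol(z_k).$$
The second inequality holds as soon as all the $z_j$ involved are deep, by the last assertion of Lemma \ref{box}. Its implied constant does not depend on $\e$. Since $\e$ is arbitrary, the corollary follows.
\end{proof}

\subsection*{Proof of Theorem \ref{entropy}}
Write $J=J_v(\fu^+/\fu)$ and $X=gLU$. Since $\cS=\cP^+\vee\sigma(X)$,
\begin{equation}\label{mi}
I(X;\ga_n\mid\cP^+)=n\big(h(\cP^+)-h(\cS)\big).
\end{equation}
Put $k=K_0n$ and $n'=K_1k$, where $K_0$ and $K_1$ are large integers independent of $n$ and of the small number $\e$ below. Let $\C\subset G$ be compact with $\P(g\in\C)>1-\e$. Let $\Omega_1$ be the event that
\begin{itemize}
\item $g(\om),g(T^n\om)\in\C$, $\ \|\mu(\ga_n)-nv\|\le\e n$ and $\|z_k-kv\|\le\e k$;
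\item $\bar\nu(\Theta_k)\le e^{\e k}\vol(z_k)$;
\item $\P(\ga_{n'}\mid\cP^+)\le e^{\e k}\,\P(\ga_{n'}\mid Z,x_{1-\ell_0},\dots,x_0)$.
\end{itemize}
Both probabilities in the last item are $e^{-n'h+o(n')}$, by \eqref{smb}, Lemma \ref{invariance} and the Shannon--McMillan--Breiman theorem. With Corollary \ref{full}, this gives $\P(\Omega_1)\ge1-3\e$ for large $n$.

Fix an atom of $\cP^+$ and a point $\om_*\in\Omega_1$ in it, and put $w=\ga_n(\om_*)$. The objects $Z$, $\bar\nu$ and $z_k$ are constant on the atom. Each point of the atom has $\xi=g(\om_*)pe^+$ with $p\in U^+$ bounded, and we identify $X$ with $pU\in U^+/U$. Write $wg(T^n\om_*)=g(\om_*)a$ with $a\in L$. Applying \eqref{bounded} at $T^n\om_*$, we see that every point of the atom with $\ga_n=w$ satisfies
$$X\in R_w:=aQa^{-1}U/U ,$$
where $Q$ is a fixed compact neighborhood of $e$ in $U^+$. We claim that
\begin{equation}\label{small}
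\P\big(\Omega_1\cap\{X\in R_w\}\mid\cP^+\big)\le e^{-nJ+O(\e n)} .
\end{equation}

Let $\kappa>0$ be small in terms of $\C$. Among the points of the atom in this event, choose a maximal family $\om_i$, with coordinates $p_i$, for which the sets $p_i\exp(\kappa B^+(z_k))U/U$ are disjoint. Each $p_i$ lies in $aQa^{-1}u$ for some bounded $u\in U$. For $K_0$ large, $u\exp(B^+(z_k))u^{-1}\subset aQa^{-1}$ by \eqref{mono}. So these disjoint sets lie in $aQ^2a^{-1}U/U$, which has measure $e^{-nJ+O(\e n)}$. Their number is therefore at most $e^{-nJ+O(\e n)}/\vol(z_k)$.

By maximality and Lemma \ref{box}, each point $\om$ of the event has coordinate in $p_i\exp(C\kappa B^+(z_k))U$ for some $i$. For $K_1$ large, the shadow $O(\ga_{n'}(\om))$ is much smaller than the inradius of $B^+(z_k)$. Also $g(\om_i)=g(\om_*)p_il_i$ with $l_i\in L$ bounded. Hence, for $\kappa$ small,
$$O(\ga_{n'}(\om))\cap\supp\bar\nu\subset\Theta_k(\om_i).$$
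Sum the last condition in the definition of $\Omega_1$ over the words $\ga_{n'}(\om)$ that arise for a given $i$. The corresponding points $\om$ have conditional probability at most $e^{\e k}\bar\nu(\Theta_k(\om_i))\le e^{2\e k}\vol(z_k)$. Summing over $i$ proves \eqref{small}.

Now condition on the atom and on $\Omega_1$, and let $\pi=\P(\Omega_1\mid\cP^+)$. The law of $X$ given $\ga_n=w$ is carried by $R_w$, and this set has mass at most $e^{-nJ+O(\e n)}/\pi$ for the law of $X$. So the mutual information of $X$ and $\ga_n$ is at least $nJ-O(\e n)+\log\pi$. Conditioning on the indicator of $\Omega_1$ changes mutual information by at most $\log2$. Thus
$$I(X;\ga_n\mid\cP^+)\ge\P(\Omega_1)\,nJ-O(\e n)-2 .$$
Compare with \eqref{mi}, and let $n\to\infty$ and then $\e\to0$. This proves \eqref{goal}.\qed

\section{Rigidity via a single slice}\label{s5}
\subsection*{Magnification}
The following is a version of Furstenberg's construction \cite{Fu}. Let $\mathcal V$ be a compact metrizable $\Ga$-space and $\mathsf y_0\in\mathcal V$. For $n$ in an infinite set, let $x^{(n)}$ be a random normal ray whose first $n$ letters have law $p_n$. Pad it on the left with a blank letter. Let $\P_n$ be the average over $0\le j<n$ of the laws of $(T^jx^{(n)},\ga_j^{-1}\mathsf y_0)$. Pass to a subsequence along which $\P_n\to\P$. Then $\P$ is a measure on $\Sigma\times\mathcal V$ that is invariant under $T(x,\mathsf y)=(Tx,x_1^{-1}\mathsf y)$. The $\sigma$-algebra $\A=\cP\vee\sigma(\mathsf y)$ is admissible for each ergodic component.

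\begin{lemma}\label{magnify}
The average of $h(\A)$ over the ergodic components of $\P$ is at least $\limsup H(p_n)/n$. The average of $v$ is $\lim\frac1n\sum_\ga p_n(\ga)\mu(\ga)$.
\end{lemma}
\begin{proof}
Let $\mathcal Q$ be a finite $\A$-measurable partition with $\P$-null boundary. Its value at $(T^jx^{(n)},\ga_j^{-1}\mathsf y_0)$ is determined by the first $j$ letters. By concavity of conditional entropy, $H_{\P_n}(x_1\mid\mathcal Q)\ge H(p_n)/n$. Pass to the limit and take the infimum over $\mathcal Q$ to bound $H_\P(x_1\mid\A)$ from below. Invariant sets belong to $\A$ modulo null sets, because $T^{-n}\A$ increases to the whole $\sigma$-algebra. So $H_\P(x_1\mid\A)$ is the average of $h(\A)$. The second assertion follows from (A3) by cutting words into long blocks.
\end{proof}

For a compact set $Y\subset\F$ put $\Ga_Y=\{\ga:O(\ga)\cap Y\ne\emptyset\}$. A \emph{microset} of $Y$ is a Hausdorff limit of sets $\ga^{-1}Y$ with $\ga\to\infty$ in $\Ga_Y$. For a positive root $\alpha$, let $\delta_\alpha(Y)$ be the abscissa of convergence of $\sum_{\ga\in\Ga_Y}e^{-s\alpha(\mu(\ga))}$. By (A2), it is positive if $\dim_H(Y\cap\La)>0$.

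\begin{theorem}\label{slice}
Suppose that $s=\delta_\alpha(Y)>0$. Then there are a non-elementary subgroup $\D<\Ga$, a microset $Y'$ of $Y$, elements $g\in G$ and $v\in\op{int}\fa^+$, and connected $v$-graded groups $\{e\}\ne U<U^+<N^+$ such that:
\begin{enumerate}
\item $Z_\D$ is the Zariski closure of $gU^+e^+$;
\item $Y'\cap gUe^+$ is Zariski dense in $gUe^+$;
\item if $\psi$ is continuous and homogeneous of degree one on $\fa^+$, and $\sum_{\ga\in\D}e^{-\psi(\mu(\ga))}<\infty$, then
$$\psi(v)\ge s\,\alpha(v)+J_v(\fu^+/\fu).$$
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal V$ be the space of compact subsets of $\F$ and $\mathsf y_0=Y$. Let $p_n$ be proportional to $e^{-s\alpha(\mu(\ga))}$ on the elements of $\Ga_Y$ of length $n$, and continue each of them to a ray ending in $Y$. By the definition of $s$, the normalizing sums are at least $e^{-o(n)}$ along a subsequence. By Lemma \ref{magnify}, a set of ergodic components of positive measure satisfies $h(\A)\ge s\alpha(v)>0$. Almost surely $\mathsf y$ is a microset containing $\xi$, so that $\mathsf y$ carries $\nu^\A$. Apply Lemma \ref{hull}, Theorem \ref{entropy} and Lemma \ref{growth} at a typical point of one of these components.
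\end{proof}

\subsection*{Proof of Theorem \ref{main}}
We use the following fact \cite{Br}: a Hausdorff limit of compact sets of dimension at most $d$, taken from a fixed bounded semialgebraic family, is semialgebraic of dimension at most $d$.

For (1), apply Theorem \ref{slice} to $Y=V$. Then $\dim U\le\dim V$. Put $c=\dim Z_\D-\dim U$. For small $\e>0$ we have $\Phi_{c+\e}(v)<s\alpha(v)+J_v(\fu^+/\fu)$. Hence $s_\D\ge c+\e>\dim Z_\D-\dim V$.

For (2), embed $\F$ as a nonsingular algebraic subset of a Euclidean space. Put $d=\dim V$ and $c=\dim\F-d$. Suppose that $\dim_H(V\cap\La)>t$ for a non-integer $t>0$ with $c+t>s_\Ga$. By the slicing theorem \cite[Chapter 10]{Ma}, a family of positive measure of affine subspaces of codimension $\lfloor t\rfloor$ meets $V\cap\La$ in dimension greater than $t-\lfloor t\rfloor$. Almost all of them meet $V$ in dimension at most $d-\lfloor t\rfloor$. So we may assume that $0<t<1$, with $\dim V\le d=\dim\F-c$ and $c+t>s_\Ga$. By the projection theorem \cite[Chapter 9]{Ma}, some linear functional $\pi$ has $\dim_H\pi(V\cap\La)>t$.

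\emph{Recording the size of the slice.} Cover $\F$ by the interiors of finitely many closed balls of diameter less than $r_0$, and small enough for the use of (A1) below. Let $D(\ga)$ be the union of those that meet $\ga^{-1}O(\ga)$. By (A2), $\ga D(\ga)$ has exponentially small diameter. Moreover there is $m_0$ such that
$$\ga\ga'D(\ga\ga')\subset\ga\big(D(\ga)\cap\ga'D(\ga')\big)$$
whenever the concatenation $\ga\ga'$ begins a normal ray and $|\ga'|\ge m_0$.

The set $I(\ga)=\pi(V\cap\ga D(\ga))$ is a union of boundedly many intervals. Let $\ell(\ga)$ be its total length. If $\ell(\ga)>0$, define
$$\mathsf W(\ga)=\Big\{\Big(\ga^{-1}\zeta,\ \frac{|I(\ga)\cap(-\infty,\pi(\zeta)]|}{\ell(\ga)}\Big):\zeta\in V\cap\ga D(\ga)\Big\}\subset\F\times[0,1],$$
and otherwise let $\mathsf W(\ga)$ be empty. These compact sets belong to one semialgebraic family and have dimension at most $d$. For a compact set $\mathsf W\subset\F\times[0,1]$, let $r(\mathsf W,\ga')\le1$ be the length of the projection of $\mathsf W\cap(\ga'D(\ga')\times[0,1])$ to $[0,1]$. It is upper semicontinuous in $\mathsf W$. For $\ga,\ga'$ as above,
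\begin{equation}\label{length}
\ell(\ga\ga')\le r(\mathsf W(\ga),\ga')\,\ell(\ga).
\end{equation}

\emph{The process.} The sets $I(\ga)$ with $\ga\in\Ga_V$ and $|\ga|=n$ cover $\pi(V\cap\La)$ and are exponentially small. Hence the sum of $\ell(\ga)^t$ over these $\ga$ is at least $e^{\e n}$, for some $\e>0$ and all large $n$. Let $p_n$ be proportional to $\ell(\ga)^t$ on them, with rays ending in $V$. Then
$$H(p_n)+t\sum p_n(\ga)\log\ell(\ga)\ge\e n .$$
Magnify $\mathsf y_0=(V,(\mathsf W(\ga))_{\ga\in\Ga})$, where $\Ga$ acts on the second entry by shifting the index and $\mathcal V$ is the orbit closure. Write $V'$ for the first entry of $\mathsf y$, and $\mathsf W$ for its coordinate indexed by the identity. Both are $\A$-measurable semialgebraic sets of dimension at most $d$.

Apply \eqref{length} along blocks of length $m\ge m_0$, and average over the starting position. Upper semicontinuity and Lemma \ref{magnify} give
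$$\int\Big(h(\A)+\frac tm\log r(\mathsf W,\ga_m)\Big)\,d\P\ge\e ,$$
where $h(\A)$ is computed on the ergodic component of the point. By Fatou's lemma there is a component on which, with positive probability,
\begin{equation}\label{positive}
h(\A)+t\limsup_{m\to\infty}\tfrac1m\log r(\mathsf W,\ga_m)>0 .
\end{equation}
In particular $h(\A)>0$. The group $\D$ of Lemma \ref{growth} is Zariski dense, so $U^+=N^+$. Also $\dim U\le d$, because $\xi\in V'$. Since $c+t>s_\Ga$, Theorem \ref{entropy} and Lemma \ref{growth} give
\begin{equation}\label{final}
h(\A)+J_v(\fn^+/\fu)\le h\le\Phi_{c+t}(v).
\end{equation}

If $\dim U<d$, then $J_v(\fn^+/\fu)\ge\Phi_{c+1}(v)$, which contradicts \eqref{final}. So $\dim Z_\A=d\ge\dim\mathsf W$. By cell decomposition, off a proper subvariety of $Z_\A$, the part of $\mathsf W$ above $Z_\A$ is locally a finite union of graphs of smooth functions. Almost surely $\xi$ avoids that subvariety, by Lemma \ref{hull}. So for large $m$,
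$$r(\mathsf W,\ga_m)\le C(\om)\op{diam}\big(Z_\A\cap\ga_mD(\ga_m)\big).$$
By (A1) and \eqref{cocycle}, $\ga_mD(\ga_m)\subset g_0a_mQa_m^{-1}e^+$ for a fixed compact set $Q\subset N^+$. Since $U$ is $v$-graded, the diameter is at most $e^{-m\chi+o(m)}$, where $\chi$ is the least eigenvalue of $-\op{ad}v$ on $\fu$. Thus $h(\A)>t\chi$ by \eqref{positive}. But $t\chi+J_v(\fn^+/\fu)\ge\Phi_{c+t}(v)$, and this again contradicts \eqref{final}.\qed

\subsection*{Self-joinings}
We return to $\Ga$, $\rho$ and $f$ from the beginning of the introduction. The self-joining $\Ga_\rho$ is an Anosov subgroup of $\so(n+1,1)\times\so(m+1,1)$, and its limit set in $\F=\S^n\times\S^m$ is the graph of $f$ \cite[Section 2]{KO2}. We identify $\fa$ with $\R^2$ so that the Cartan projection records the two hyperbolic displacements. The positive roots are $\alpha_1(v)=v_1$ and $\alpha_2(v)=v_2$, and $N^+=\R^n\times\R^m$. For $\D<\Ga$, we now write $Z_\D$ for the variety attached to $(\op{id}\times\rho)(\D)$. For a compact set $Y\subset\La$ put $Y_\rho=(\op{id}\times f)(Y)$. The first projection of a shadow $O(\ga)$ has diameter $O(e^{-\alpha_1(\mu(\ga))})$, so
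$$\dim_HY\le\delta_{\alpha_1}(Y_\rho).$$
The next lemma is the argument of Dal'Bo and Kim \cite{DK}.

\begin{lemma}\label{goursat}
Let $\D<\Ga$ be non-elementary, and let $S_1$ and $S_2$ be the smallest spheres containing the limit sets of $\D$ and $\rho(\D)$. Either $Z_\D=S_1\times S_2$, or there is a $\rho$-equivariant M\"obius map $S_1\to S_2$. In the second case this map agrees with $f$ on the limit set of $\D$.
\end{lemma}
\begin{proof}
The Zariski closure of the image of $\D$ in the M\"obius group of $S_i$ contains the identity component \cite{CG}, and the Lie algebra of that group is simple. By Goursat's lemma, the Lie algebra of the Zariski closure in the product is either the whole product or the graph of an isomorphism. In the first case $Z_\D=S_1\times S_2$. In the second, the isomorphism is induced by a M\"obius map. That map is equivariant because $\D$ normalizes the graph. It matches attracting fixed points, and so agrees with $f$ on the limit set.
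\end{proof}

We need a description of the microsets of $Y_\rho$. Suppose that $\ga_i^{-1}Y_\rho\to Y'$. By (A2), write $\ga_i=k_i\exp(\mu(\ga_i))q_i$ with $k_i^+\in Y_\rho$. We may assume that $k_i$ converges and that $q_i\to q$. Since $Y'$ lies in the graph of an injective map, all but at most two points of $qY'$ lie in the chart $N^+e^+=\R^n\times\R^m$. Writing $\mu(\ga_i)=(s_i,t_i)$, each of those points is a limit of the form
\begin{equation}\label{blow}
\lim\,(e^{s_i}\zeta_i,\ e^{t_i}\zeta_i'),\qquad(\zeta_i,\zeta_i')\in k_i^{-1}Y_\rho,\quad(\zeta_i,\zeta_i')\to(0,0).
\end{equation}

Theorem \ref{curve} is a special case of the following statement. Put $\delta_1=\delta(\Ga)$ and $\delta_2=\delta(\rho(\Ga))$.

\begin{theorem}\label{product}
Let $M_1\subset\S^n$ and $M_2\subset\S^m$ be $C^1$ submanifolds of codimensions $c_1$ and $c_2$. If
$$\dim_H\{\xi\in\La\cap M_1:f(\xi)\in M_2\}>s>\max\Big\{0,\ \delta_1-c_1-c_2\frac{\delta_1}{\delta_2}\Big\},$$
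then there is a non-elementary $\D<\Ga$ with $\delta(\D)\ge s$ and $Z_\D\ne\S^n\times\S^m$.
\end{theorem}
\begin{proof}
The set in question is $\sigma$-compact, so it has a compact subset $Y$ of dimension greater than $s$. Apply Theorem \ref{slice} to $Y_\rho$ and $\alpha_1$. Part (3) gives $\delta(\D)\ge s$. The limits \eqref{blow} lie in a product of two tangent spaces, of codimensions $c_1$ and $c_2$. By part (2), the projections of $\fu$ to $\R^n$ and $\R^m$ have codimensions at least $c_1$ and $c_2$. If $Z_\D=\S^n\times\S^m$, then $U^+=N^+$, and part (3) gives
$$\min\{\delta_1v_1,\delta_2v_2\}\ge(s+c_1)v_1+c_2v_2 .$$
Hence $(s+c_1)/\delta_1+c_2/\delta_2\le1$, contrary to the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
Here $c_1=n-1$, $c_2=1$ and $\delta_1,\delta_2\le n$. So
$$\delta_1-c_1-c_2\delta_1/\delta_2\le\delta_1(1-1/n)-(n-1)\le0 .$$
Theorem \ref{product} gives a non-elementary $\D$ with $Z_\D\ne\S^n\times\S^n$. Lemma \ref{goursat} then gives one of the two alternatives.
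\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Choose a compact set $Y$ of dimension greater than $s$ on which $f=\phi$. Apply Theorem \ref{slice} to $Y_\rho$ and $\alpha_1$. Part (3) gives
\begin{equation}\label{last}
\delta(\D)\,v_1\ge s\,v_1+J_v(\fu^+/\fu),
\end{equation}
and in particular $\delta(\D)\ge s$. By Lemma \ref{goursat}, it remains to exclude $Z_\D=S_1\times S_2$.

In \eqref{blow} we may assume that $e^{t_i-s_i}\to r\in[0,\infty]$. Since $\phi$ is a $C^1$ immersion, $\|\zeta_i\|$ and $\|\zeta_i'\|$ are comparable. If $r$ were $0$ or $\infty$, all the limits would lie in one of the two factors. Then $Y'$ would be finite, contrary to part (2). So $0<r<\infty$, and the limits lie in the graph of an injective linear map, namely $r$ times a derivative of $\phi$. By part (2), both projections of $\F$ are injective on a non-empty open subset of $gUe^+$. They are linear on $\fu$, so they are injective on $\fu$.

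As $\fu$ is non-zero and $v$-graded, this forces $v_1=v_2$. It also gives $\dim U\le\dim S_2$. If $Z_\D=S_1\times S_2$, then $J_v(\fu^+/\fu)\ge v_1\dim S_1$, and \eqref{last} yields $\delta(\D)>\dim S_1$. This is impossible for a discrete group whose limit set lies in $S_1$.
\end{proof}

\end{document}
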